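\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[left=2.3cm,right=2.3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{Rk}{Remark}
\newtheorem{ex}{Example}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}
\newcommand*\diff{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\TV}{\mathrm{TV}}

\begin{document}

\title{Absolute continuity of limiting distributions for horocycle flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Horocycle flow, limiting distribution, absolute continuity, total variation}
\subjclass[2020]{Primary 37A17, 37D40; Secondary 60F05}

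\begin{abstract}
Bufetov and Forni showed that normalized ergodic integrals of the horocycle flow on a compact hyperbolic surface approach, in distribution, either a fixed compactly supported law or a quasi-periodic family of such laws.
We prove that all these laws are absolutely continuous.
Each is equivalent to Lebesgue measure on an interval, and its density lies in $L^{q}$ for some $q>1$ but is never of class $C^{4}$ on the line.
We also prove that the convergence holds in total variation, at a polynomial rate unless the leading term contains a logarithm.
As a consequence, along almost every orbit the set of times at which the integral is positive has a logarithmic density.
No hypothesis is made on the multiplicities of the Laplace eigenvalues or on linear relations between the spectral parameters.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

In 1936 Hedlund \cite{He} proved that every horocycle on a compact hyperbolic surface is dense in the unit tangent bundle.
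Furstenberg \cite{Fu} later showed that every horocycle is equidistributed.
The integral of a continuous function of mean zero along a horocycle arc of length $T$ is therefore $o(T)$, and one wants to know how this error term fluctuates.

Burger \cite{Bu} gave power-saving bounds in terms of the first Laplace eigenvalue.
In \cite{FF} Flaminio and Forni classified the distributions invariant under the flow and used them to describe the size of the integrals.
They found that the central limit theorem fails for generic smooth functions.

The limit theorem that replaces it is due to Bufetov and Forni \cite{BF}.
When a Laplace eigenvalue below $\frac14$ dominates, the normalized integrals converge in distribution to a compactly supported law.
For functions supported on the principal series, they approach a family of compactly supported laws that moves quasi-periodically with $\log T$.
Ravotti \cite{Rav} gave a shorter proof, based on a method of Ratner \cite{Rat}.

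Both papers describe the limiting laws as non-atomic.
The reason given in \cite{BF} is that the limiting random variable is not constant, which excludes a Dirac mass.
As far as we know, it has remained open whether any of these laws has a density.
The difficulty is that the limiting variables are functions of Weierstrass type, with no derivative along the geodesic flow.

\medskip

In this paper we prove that all these laws have densities, and that the limit theorems hold in total variation (Theorem~\ref{Th_main}).
We then determine where the densities are positive and bound their smoothness from above (Theorem~\ref{Th_shape}).

The proof uses the one-parameter subgroup of $\mathrm{PSL}_2(\R)$ that fixes the two points at infinity attached to the ends of the horocycle arc.
Along this subgroup, the normalized integrals have two derivatives bounded independently of $T$.
The first derivative is again of Weierstrass type in the geodesic direction, and its oscillation prevents it from being small on a large set.
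The closest earlier argument that we know is that of Forni and Kanigowski \cite{FK} for Heisenberg nilflows.
They bound sublevel sets of the corresponding functionals by means of analyticity along a foliation.

\subsection{Setting}

Let $\Gamma$ be a cocompact lattice in $G=\mathrm{PSL}_2(\R)$, let $M=\Gamma\backslash G$, and let $\vol$ be the invariant probability measure on $M$.
We regard
\[
X=\begin{pmatrix}\frac12&0\\0&-\frac12\end{pmatrix},\qquad
U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
V=\begin{pmatrix}0&0\\1&0\end{pmatrix}
\]
as vector fields on $M$.
The geodesic and horocycle flows are the right translations by $a_t=\exp(tX)$ and $u_s=\exp(sU)$.
They satisfy $a_tu_sa_{-t}=u_{e^ts}$.
We write $W^{\ell}(M)$ for the $L^2$ Sobolev space of order $\ell$.

Throughout the paper, $f\in W^{\ell}(M)$ is real-valued with mean zero, and $\ell>\frac92$.
In particular $f$ is of class $C^3$.
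Implied constants may depend on $\Gamma$ and $f$.
For a continuous function $g$ on $M$, put
\[
S_g(x,T)=\int_0^Tg(xu_s)\diff s,\qquad
I_t(g)(y)=S_g(ya_{-t},e^t)=e^t\int_0^1g(yu_sa_{-t})\diff s .
\]
The random variables $S_g(\cdot,e^t)$ and $I_t(g)$ on $(M,\vol)$ have the same law.

Let $\mathcal{Z}$ be the set of complex numbers $\rho$ such that $\rho(1-\rho)$ is a positive eigenvalue of the Laplacian of $\Gamma\backslash\mathbf{H}$.
Finitely many of them lie in the interval $(0,1)$, and all the others lie on the line $\re\rho=\frac12$.
We start from the following form of the expansion of \cite{BF,Rav}.
Since we need it with two derivatives, a proof is included in Section~\ref{sub_expansion}.

\begin{prop}\label{Prop_expansion}
There are continuous functions $A_\rho$ $(\rho\in\mathcal Z)$ and $A_*$ on $M$, with $\sum_{\rho}|\rho|^2\|A_\rho\|_\infty<\infty$, such that
\[
I_t(f)=\sum_{\rho\in\mathcal Z}e^{\rho t}A_\rho+te^{t/2}A_*+R_t,
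\qquad
\|\partial_t^{\,j}R_t\|_\infty\ll 1+t\qquad(t\geq0,\ j=0,1,2).
\]
\end{prop}

If all these coefficients vanish, then $S_f(x,T)\ll\log T$ for $T\geq2$.
We exclude this case and normalize by the largest term present.

\begin{defi}\label{Def_growth}
We say that $f$ has \emph{polynomial growth} if at least one of the functions $A_\rho$, $A_*$ is non-zero.
We then attach the following data to $f$.
\begin{enumerate}
\item The \emph{exponent} $H\in(0,1)$ is the largest of the numbers $\re\rho$ with $A_\rho\neq0$, together with $\frac12$ if $A_*\neq0$.
We put $\kappa=1$ if $H=\frac12$ and $A_*\neq0$, and $\kappa=0$ otherwise.
For $t\geq1$ let
\[
N(t)=t^\kappa e^{Ht}.
\]
\item If $\kappa=0$, let $\mathcal Z_f=\{\rho:\re\rho=H,\ A_\rho\neq0\}$ and $\theta(t)=(e^{it\im\rho})_{\rho\in\mathcal Z_f}$.
Let $\T_f$ be the closure of $\theta(\R)$ in the product of unit circles indexed by $\mathcal Z_f$.
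It is a compact abelian group.
For $\theta\in\T_f$ put
\[
Z_\theta=\sum_{\rho\in\mathcal Z_f}\theta_\rho A_\rho .
\]
If $\kappa=1$, let $\T_f$ be the trivial group and put $Z_\theta=A_*$.
\item The \emph{limiting distributions} of $f$ are the laws $\mu_\theta$ of the functions $Z_\theta$ on $(M,\vol)$.
\end{enumerate}
\end{defi}

Write $F_t=I_t(f)/N(t)$.
The elements of $\mathcal Z$ have only finitely many real parts, so there is $\delta_0>0$ such that
\begin{equation}\label{Eq_approx}
\|F_t-Z_{\theta(t)}\|_\infty\ll
\begin{cases}e^{-\delta_0t}&\text{if }\kappa=0,\\ t^{-1}&\text{if }\kappa=1.\end{cases}
\end{equation}
The map $\theta\mapsto Z_\theta$ is continuous for the uniform norm, and $\theta([t_0,\infty))$ is dense in $\T_f$ for every $t_0$.
Hence every $Z_\theta$ is a uniform limit of functions $F_{t_k}$ with $t_k\to\infty$ and $\theta(t_k)\to\theta$.
In particular $Z_\theta$ is real-valued and has mean zero.

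\begin{ex}\label{Ex_cases}
\begin{enumerate}
\item If $H>\frac12$, the group $\T_f$ is trivial and there is a single limiting distribution.
This is the complementary series case of \cite[Th.~1.4]{BF}.
\item If $H=\frac12$ and $\kappa=0$, the group $\T_f$ is determined by the rational relations between the numbers $\im\rho$, $\rho\in\mathcal Z_f$.
This contains the principal series case of \cite[Th.~1.5]{BF}.
\item The case $\kappa=1$ can occur only if $\frac14$ is a Laplace eigenvalue.
\end{enumerate}
\end{ex}

\subsection{Regularity questions for horocycle integrals}

For $T\geq e$, let $\nu_T$ be the law of $S_f(\cdot,T)/N(\log T)$.
By \eqref{Eq_approx}, the measures $\nu_T$ and $\mu_{\theta(\log T)}$ give nearly the same integral to any fixed Lipschitz function.
This does not determine the proportion of points at which $S_f(x,T)>0$, since $\mu_\theta$ might charge the origin.
Nor does it give information about sets that vary with $T$, such as those defined by conditions on $S_f(x,T)$ modulo $1$.

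We therefore ask whether $\mu_\theta$ has a density, and whether the approximation holds on all Borel sets at once.
For a finite signed measure $\nu$ on $\R$ we write
\[
\|\nu\|_{\TV}=\sup\Bigl\{\Bigl|\int\phi\diff\nu\Bigr| : \phi\in C(\R),\ \|\phi\|_\infty\leq1\Bigr\}.
\]
To study the sign along a single orbit we use the following notion.

\begin{defi}\label{Def_logdens}
For $x\in M$, the \emph{logarithmic density of positive values} is
\[
\delta(f,x)=\lim_{Y\to\infty}\frac1Y\int_0^Y\mathbf 1_{>0}\bigl(S_f(x,e^t)\bigr)\diff t,
\]
when this limit exists.
\end{defi}

\section{Statement of the results}

\subsection{Absolute continuity and convergence in total variation}

The main result answers both questions.

\begin{theo}\label{Th_main}
Let $f\in W^{\ell}(M)$, $\ell>\frac92$, be a real-valued function of mean zero and polynomial growth.
There exists $\gamma>0$ with the following properties.
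\begin{enumerate}
\item\label{It_ac} For every $\theta\in\T_f$, the distribution $\mu_\theta$ has a density $p_\theta$ with respect to Lebesgue measure.
Uniformly in $\theta$ and $h\in\R$,
\[
\int_\R|p_\theta(z+h)-p_\theta(z)|\diff z\ll|h|^\gamma .
\]
The map $\theta\mapsto p_\theta$ is continuous into $L^1(\R)$, and is bounded in $L^q(\R)$ for each $1\leq q<1+\gamma$.
\item\label{It_TV} For $T\geq e$,
\[
\bigl\|\nu_T-\mu_{\theta(\log T)}\bigr\|_{\TV}\ll
\begin{cases}T^{-\gamma}&\text{if }\kappa=0,\\ (\log T)^{-\gamma}&\text{if }\kappa=1.\end{cases}
\]
\end{enumerate}
\end{theo}

The proof occupies Section~\ref{Sec_proof}.

\begin{Rk}
\begin{enumerate}
\item The limit theorems of \cite{BF} concern functions in $W^\ell(M)$ with $\ell>\frac{11}2$, and the convergence there is weak convergence.
Theorem~\ref{Th_main} covers all these functions (see Corollary~\ref{Cor_BF}).
\item The conclusion holds for every $\theta$, and the proof needs no information on the size of $\T_f$.
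We do not address the conjecture of \cite{BF} that the normalized laws fail to converge in the principal series case.
\item The exponent $\gamma$ depends on $f$.
It comes from a compactness argument (Lemma~\ref{Lem_lower}) and is not explicit.
\end{enumerate}
\end{Rk}

\subsection{Further properties of the densities}

Since $M$ is compact and connected, the range of $Z_\theta$ is an interval $[m_\theta^-,m_\theta^+]$, and this interval is the support of $\mu_\theta$.
The next result describes $\mu_\theta$ inside the interval and near its ends.

\begin{theo}\label{Th_shape}
Let $f$ be as in Theorem~\ref{Th_main}, and let $\theta\in\T_f$.
\begin{enumerate}
\item\label{It_pos} On each compact subinterval of $(m_\theta^-,m_\theta^+)$, the density $p_\theta$ is bounded below almost everywhere by a positive constant.
Thus $\mu_\theta$ is equivalent to Lebesgue measure on $[m_\theta^-,m_\theta^+]$.
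\item\label{It_edge} For $0<\epsilon\leq1$ one has
\[
\mu_\theta\bigl([m_\theta^+-\epsilon,m_\theta^+]\bigr)\gg\epsilon^{\frac12+\frac2H},
\]
and the same bound holds at $m^-_\theta$.
Consequently $p_\theta$ does not agree almost everywhere with a function in $C^k(\R)$ for any integer $k\geq\frac2H-\frac12$.
\end{enumerate}
\end{theo}

We prove this in Section~\ref{Sec_shape}.
In the cases treated in \cite{BF} one has $H\geq\frac12$, so the density is never of class $C^4$.
We have not determined whether it is always bounded or continuous.

\section{Applications to old and new limit theorems}

\subsection{The theorems of Bufetov and Forni}

In \cite{BF} the ergodic integrals are divided by their standard deviation.
Let $\nu_T^*$ and $\mu_\theta^*$ be the dilates of $\nu_T$ and $\mu_\theta$ that have variance $1$.
By \eqref{Eq_approx}, the measures $\mu^*_\theta$ are exactly the weak limit points of $\nu_T^*$ as $T\to\infty$.

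\begin{cor}\label{Cor_BF}
Let $f$ be as in Theorem~\ref{Th_main}, with $\kappa=0$.
Every weak limit point of $\nu_T^*$ is absolutely continuous.
There is $\gamma'>0$ such that, for all large $T$,
\[
\|\nu_T^*-\mu^*_{\theta(\log T)}\|_{\TV}\ll T^{-\gamma'}.
\]
\end{cor}

\begin{proof}
No $Z_\theta$ vanishes identically, so $\|Z_\theta\|_2\gg1$ by compactness of $\T_f$.
Put $t=\log T$ and $c_t=\|Z_{\theta(t)}\|_2/\|F_t\|_2$.
Then $c_t=1+O(e^{-\delta_0t})$, and $\|c_tF_t-Z_{\theta(t)}\|_\infty\ll e^{-\delta_0t}$.
Apply Lemma~\ref{Lem_compare} below to $c_tF_t$, and dilate both laws by $\|Z_{\theta(t)}\|_2^{-1}$.
A dilation does not change the total variation norm.
\end{proof}

\subsection{New applications}

\subsubsection{Values on a fine scale.}

Convergence in total variation gives information on the integrals before normalization.

\begin{cor}
Let $f$ be as in Theorem~\ref{Th_main}, with $\kappa=0$.
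There is $\gamma'>0$ such that, for $T\geq e$, every Borel set $E\subset\R$ of Lebesgue measure $|E|$, and every real $\xi$ with $|\xi|\geq1$,
\[
\vol\{x:S_f(x,T)\in E\}\ll\bigl(|E|T^{-H}\bigr)^{\gamma'}+T^{-\gamma'},
\qquad
\int_Me^{i\xi S_f(x,T)}\diff\!\vol(x)\ll T^{-\gamma'}.
\]
In particular $S_f(\cdot,T)$ becomes equidistributed modulo $1$.
\end{cor}

\begin{proof}
Replace $\nu_T$ by $\mu_{\theta(\log T)}$ using Theorem~\ref{Th_main}(\ref{It_TV}).
The first bound then follows from H\"older's inequality and the $L^q$ bound on $p_\theta$.
For the second, Theorem~\ref{Th_main}(\ref{It_ac}) with $h=\pi/\zeta$ gives $\int e^{i\zeta z}p_\theta(z)\diff z\ll|\zeta|^{-\gamma}$, and we take $\zeta=\xi T^H$.
\end{proof}

\subsubsection{The sign along an orbit.}

The density $\delta(f,x)$ is an analogue of the densities attached to prime number races by Rubinstein and Sarnak \cite{RS}.
The parity condition below, and its use to prove symmetry, are due to Devin \cite[Th.~2.3]{De} in the setting of $L$-functions.

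\begin{cor}\label{Cor_bias}
Let $f$ be as in Theorem~\ref{Th_main}, and let $\diff\theta$ be the Haar probability measure of $\T_f$.
For almost every $x\in M$ the density $\delta(f,x)$ exists, and
\[
\delta(f,x)=\int_{\T_f}\int_0^\infty p_\theta(z)\diff z\diff\theta\in(0,1).
\]
Suppose moreover that $\kappa=0$, and that $\sum k_\rho$ is even for every finite integer relation $\sum_{\rho\in\mathcal Z_f}k_\rho\im\rho=0$.
Then this density equals $\frac12$.
\end{cor}

\begin{proof}
The geodesic flow is mixing and translation by $\theta(t)$ is ergodic on $\T_f$, so their product is ergodic.
By Birkhoff's theorem, the forward orbit of almost every $(x,\theta)$ is equidistributed in $M\times\T_f$.
This property is preserved by translations in the second coordinate.
Hence $(xa_t,\theta(t))_{t\geq0}$ is equidistributed for almost every $x$.

By \eqref{Eq_approx}, we have $S_f(x,e^t)/N(t)=Z_{\theta(t)}(xa_t)+o(1)$.
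For such $x$, the distribution of this function of $t\in[1,Y]$ therefore converges weakly to $\int\mu_\theta\diff\theta$.
By Theorem~\ref{Th_main} the limit gives no mass to $0$, and the formula follows.
Each $\mu_\theta$ has a density and mean zero, so it charges both half-lines.

The characters of the product of circles that are trivial on $\T_f$ are the monomials $\prod\theta_\rho^{k_\rho}$ with $\sum k_\rho\im\rho=0$.
Under the parity condition they are all trivial at the point $(-1)_{\rho\in\mathcal Z_f}$, so this point belongs to $\T_f$.
Translation by it changes $Z_\theta$ into $-Z_\theta$.
Thus $\int\mu_\theta\diff\theta$ is symmetric.
\end{proof}

\section{Proof of Theorem \ref{Th_main}}\label{Sec_proof}

Put
\[
B=X+V,\qquad b_\tau=\exp(\tau B).
\]
The M\"obius transformations $b_\tau$ fix $0$ and $1$.
Since $B$ is conjugate to $X$ in $G$, right translation by $b_\tau$ is a mixing, volume-preserving flow on $M$.

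We call a continuous function $F:M\to\R$ \emph{$L$-regular} if the derivative $BF(y)=\frac{\mathrm d}{\mathrm d\tau}F(yb_\tau)\big|_{\tau=0}$ exists everywhere, is continuous, and satisfies
\[
|BF(yb_\tau)-BF(y)|\leq L|\tau|\qquad(y\in M,\ \tau\in\R).
\]
Taylor's formula then gives $\|BF\|_\infty\leq2\|F\|_\infty/\tau+L\tau/2$ for all $\tau>0$.
Optimizing in $\tau$ yields Landau's inequality
\begin{equation}\label{Eq_Landau}
\|BF\|_\infty\leq2\sqrt{L\|F\|_\infty}.
\end{equation}
Theorem~\ref{Th_main} will be deduced from the following statement.

\begin{prop}\label{Prop_key}
There are $L>0$ and $\alpha\in(0,1]$ such that:
\begin{enumerate}
\item\label{It_regular} the functions $F_t$ $(t\geq1)$ and $Z_\theta$ $(\theta\in\T_f)$ are all $L$-regular;
\item\label{It_sublevel} $\vol\{|BZ_\theta|\leq\epsilon\}\ll\epsilon^\alpha$, uniformly in $\theta\in\T_f$ and $\epsilon>0$.
\end{enumerate}
\end{prop}

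Section~\ref{sub_expansion} contains the proof of Proposition~\ref{Prop_expansion}.
Part (\ref{It_regular}) of Proposition~\ref{Prop_key} is proved in Section~\ref{sub_smooth}, and part (\ref{It_sublevel}) in Sections~\ref{sub_osc} and~\ref{sub_sublevel}.
Section~\ref{sub_end} derives the theorem by an integration by parts.

\subsection{Preliminary result on the expansion of the integrals}\label{sub_expansion}

We use Ratner's differential equation, in the form adapted to horocycle integrals by Ravotti \cite{Rav}.

\begin{proof}[Proof of Proposition~\ref{Prop_expansion}]
Let $\square=-X^2+X-UV$ be the Casimir operator.
The space $L^2(M)$ is the orthogonal sum of its eigenspaces.
The positive eigenvalues are those of the Laplacian of $\Gamma\backslash\mathbf H$, and the others have the form $n-n^2$ with $n\geq1$ an integer (see \cite{FF}).
By Weyl's law, there are $O(\Lambda)$ distinct eigenvalues in $[-\Lambda,\Lambda]$ for $\Lambda\geq1$.
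Write $f=\sum_\lambda f_\lambda$ accordingly, and put
\[
K_\lambda=\|f_\lambda\|_{C^1}+(1+|\lambda|)^{1/2}\|f_\lambda\|_\infty .
\]

We define the Sobolev norms with the elliptic operator $\Delta=-X^2-\frac12(U^2+V^2)$, which commutes with $\square$.
The decomposition of $f$ is then orthogonal in $W^\ell(M)$, and so converges in $C^3(M)$.
The operators
\[
\Delta-\square=-\tfrac12(U-V)^2,\qquad \Delta+\square=-2X^2-\tfrac12(U+V)^2
\]
are non-negative, so $\Delta\geq|\lambda|$ on the eigenspace of $\lambda$.
Choose $\sigma$ with $\frac52<\sigma<\ell-2$.
Sobolev's inequality in dimension $3$ gives
\[
K_\lambda\ll\|f_\lambda\|_{W^\sigma}\leq(1+|\lambda|)^{(\sigma-\ell)/2}\|f_\lambda\|_{W^\ell}.
\]
Since $\sum_\lambda(1+|\lambda|)^{1+\sigma-\ell}$ converges, the Cauchy--Schwarz inequality yields
\begin{equation}\label{Eq_summable}
\sum_\lambda(1+|\lambda|)^{1/2}K_\lambda<\infty .
\end{equation}

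For $g\in C^1(M)$ one has $\partial_s[g(yu_sa_{-t})]=e^t(Ug)(yu_sa_{-t})$ and $\partial_t[g(yu_sa_{-t})]=-(Xg)(yu_sa_{-t})$.
Hence
\begin{equation}\label{Eq_basic}
\partial_tI_t(g)=I_t\bigl((1-X)g\bigr),\qquad I_t(Ug)(y)=g(yu_1a_{-t})-g(ya_{-t}).
\end{equation}
Fix $\lambda$ and $y$, and write $I(t)=I_t(f_\lambda)(y)$.
The equation $\square f_\lambda=\lambda f_\lambda$ and \eqref{Eq_basic} give
\begin{equation}\label{Eq_ODE}
I''-I'+\lambda I=E,\qquad E(t)=Vf_\lambda(ya_{-t})-Vf_\lambda(yu_1a_{-t})\ll K_\lambda .
\end{equation}
For each root $\rho$ of $\rho(1-\rho)=\lambda$, the function $P_\rho=I'-(1-\rho)I$ satisfies $P_\rho'-\rho P_\rho=E$ and $P_\rho(0)\ll K_\lambda$.
If $\re\rho>0$, it follows that
\begin{equation}\label{Eq_P}
P_\rho(t)=e^{\rho t}\Bigl(P_\rho(0)+\int_0^\infty e^{-\rho\tau}E(\tau)\diff\tau\Bigr)-\int_t^\infty e^{\rho(t-\tau)}E(\tau)\diff\tau .
\end{equation}
When $\rho\neq\frac12$ we recover $I$ and $I'$ from
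\begin{equation}\label{Eq_recover}
I=\frac{P_\rho-P_{1-\rho}}{2\rho-1},\qquad I'=\frac{\rho P_\rho-(1-\rho)P_{1-\rho}}{2\rho-1}.
\end{equation}
There are four cases.
\begin{itemize}
\item Let $\lambda>0$, $\lambda\neq\frac14$.
The spectrum is discrete, so $\re\rho\gg1$ and $|2\rho-1|\asymp|\rho|\asymp(1+\lambda)^{1/2}$ for both roots.
By \eqref{Eq_P} and \eqref{Eq_recover}, we have $I=e^{\rho t}A_\rho(y)+e^{(1-\rho)t}A_{1-\rho}(y)+R$.
The coefficients are continuous in $y$, and
\[
A_\rho,\ A_{1-\rho},\ R\ll K_\lambda/|\rho|,\qquad R'\ll K_\lambda .
\]
Since $R$ also solves \eqref{Eq_ODE}, we get $R''\ll|\rho|K_\lambda$.
\item Let $\lambda=\frac14$.
Then $(e^{-t/2}I)''=e^{-t/2}E$.
Hence $I=e^{t/2}(A_{1/2}(y)+tA_*(y))+R$ with continuous coefficients, where
\[
R(t)=\int_t^\infty(\tau-t)e^{(t-\tau)/2}E(\tau)\diff\tau .
\]
The functions $R$, $R'$ and $R''$ are $O(K_\lambda)$.
\item Let $\lambda=0$.
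Formula \eqref{Eq_P} with $\rho=1$ gives $I'=ce^t+O(K_0)$ for some $c=c(y)$.
The function $f_0$ has mean zero, so $e^{-t}I(t)\to0$ by unique ergodicity \cite{Fu}.
Thus $c=0$, and $I,I',I''\ll(1+t)K_0$.
\item Let $\lambda=n-n^2$ with $n\geq2$.
Trivially $P_n(t)=O_n(e^t)$, so the coefficient of $e^{nt}$ in \eqref{Eq_P} vanishes and $P_n\ll K_\lambda$.
Integrating the equation for $P_{1-n}$ from $0$ gives $P_{1-n}\ll K_\lambda$.
By \eqref{Eq_recover} and \eqref{Eq_ODE}, we obtain $I\ll K_\lambda/n$, $I'\ll K_\lambda$ and $I''\ll nK_\lambda$.
\end{itemize}
Summing over $\lambda$ with the help of \eqref{Eq_summable} proves the proposition.
\end{proof}

From now on we write $D=1-X$.
By \eqref{Eq_basic}, $I_t(D^jf)=\partial_t^{\,j}I_t(f)$ for $j=0,1,2$.
Proposition~\ref{Prop_expansion} for $T\geq1$, and the trivial bound for $T\leq1$, give
\[
S_{D^jf}(x,T)\ll T^H\bigl(\log(2+T)\bigr)^\kappa\qquad(T\geq0).
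\]
It follows that
\begin{equation}\label{Eq_upper}
S_{D^jf}(x,\sigma e^t)\ll\sigma^HN(t)\qquad(x\in M,\ 0\leq\sigma\leq2,\ t\geq1,\ j=0,1,2).
\end{equation}

\subsection{A direction of smoothness}\label{sub_smooth}

For $\varphi\in C^1([0,1])$ define the weighted integral
\[
I_t(g,\varphi)(y)=e^t\int_0^1\varphi(s)g(yu_sa_{-t})\diff s .
\]
It is bounded by $e^t\|g\|_\infty\|\varphi\|_\infty$.
For $g=D^jf$, an integration by parts and \eqref{Eq_upper} give the better bound
\begin{equation}\label{Eq_weighted}
I_t(D^jf,\varphi)\ll\|\varphi\|_{C^1}N(t)\qquad(t\geq1,\ j=0,1,2).
\end{equation}
Differentiating $I_t(g,\varphi)$ in a general direction produces boundary terms of size $e^t$.
In the direction $B$ they vanish.

\begin{lem}\label{Lem_B}
For $g\in C^1(M)$ and $\varphi\in C^1([0,1])$,
\[
B\,I_t(g,\varphi)=I_t\bigl(Dg,(2s-1)\varphi\bigr)-I_t\bigl(g,s(1-s)\varphi'\bigr)+e^{-t}I_t(Vg,\varphi).
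\]
\end{lem}

\begin{proof}
Matrix multiplication gives
\[
a_tu_{-s}\,B\,u_sa_{-t}=e^ts(1-s)U+(1-2s)X+e^{-t}V .
\]
The derivative of $g(yb_\tau u_sa_{-t})$ at $\tau=0$ is therefore
\[
s(1-s)\,\partial_s\bigl[g(yu_sa_{-t})\bigr]+(1-2s)(Xg)(yu_sa_{-t})+e^{-t}(Vg)(yu_sa_{-t}).
\]
Multiply by $e^t\varphi(s)$ and integrate over $[0,1]$.
In the first term integrate by parts.
There is no boundary contribution, because $s(1-s)$ vanishes at $0$ and $1$.
Since $(s(1-s)\varphi)'=(1-2s)\varphi+s(1-s)\varphi'$, the formula follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_key}(\ref{It_regular})]
Lemma~\ref{Lem_B} gives
\begin{equation}\label{Eq_BI}
B\,I_t(f)=I_t(Df,2s-1)+e^{-t}I_t(Vf)=I_t(Df,2s-1)+O(1).
\end{equation}
Apply the lemma again to the two terms of the middle expression, and bound trivially every term that carries a factor $e^{-t}$.
By \eqref{Eq_weighted},
\[
B^2I_t(f)=I_t\bigl(D^2f,(2s-1)^2\bigr)-I_t\bigl(Df,2s(1-s)\bigr)+O(1)\ll N(t).
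\]
Hence there is $L$ such that $F_t$ is $L$-regular for all $t\geq1$.

Given $\theta$, choose $t_k\to\infty$ with $\theta(t_k)\to\theta$, so that $F_{t_k}\to Z_\theta$ uniformly.
The differences $F_{t_k}-F_{t_l}$ are $2L$-regular.
By \eqref{Eq_Landau}, the sequence $BF_{t_k}$ is Cauchy for the uniform norm.
Therefore $Z_\theta$ is $L$-regular and $BF_{t_k}\to BZ_\theta$ uniformly.
\end{proof}

This proof and \eqref{Eq_BI} also show that, along any such sequence $t_k$,
\begin{equation}\label{Eq_limits}
B^jZ_\theta=\lim_{k\to\infty}\frac{I_{t_k}\bigl(D^jf,(2s-1)^j\bigr)}{N(t_k)}\qquad(j=0,1),
\end{equation}
uniformly on $M$.

\subsection{Oscillation along geodesics}\label{sub_osc}

We first show that, up to a constant, the bound \eqref{Eq_upper} for $Df$ is attained on every long horocycle arc.

\begin{lem}\label{Lem_lower}
There is $c>0$ such that, for all sufficiently large $T$ and all $x\in M$,
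\[
\max_{0\leq T'\leq T}|S_{Df}(x,T')|\geq cN(\log T).
\]
\end{lem}

\begin{proof}
Put $Y_\theta=\sum_{\rho\in\mathcal Z_f}\rho\,\theta_\rho A_\rho$ if $\kappa=0$, and $Y_\theta=\frac12A_*$ if $\kappa=1$.
The function $(y,\theta)\mapsto Y_\theta(y)$ is continuous, and Proposition~\ref{Prop_expansion} gives
\begin{equation}\label{Eq_Y}
\bigl\|I_t(Df)/N(t)-Y_{\theta(t)}\bigr\|_\infty\longrightarrow0\qquad(t\to\infty).
\end{equation}

We claim that no $Y_\theta$ vanishes identically.
Suppose that $Y_{\theta_0}=0$, and take $t_k\to\infty$ with $\theta(t_k)\to\theta_0$.
Then $S_{Df}(x,e^{t_k})=o(N(t_k))$ uniformly in $x$.
Fix $\tau\geq0$, and cut an arc of length $e^{t_k+\tau}$ into $\lfloor e^\tau\rfloor$ arcs of length $e^{t_k}$ and one shorter arc.
Using \eqref{Eq_upper} for the last piece, we get
\[
\|I_{t_k+\tau}(Df)\|_\infty\leq\bigl(C+o(1)\bigr)N(t_k)\qquad(k\to\infty),
\]
with $C$ independent of $\tau$.
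Dividing by $N(t_k+\tau)$ gives $\|Y_{\theta_0\theta(\tau)}\|_\infty\leq Ce^{-H\tau}$.
For every $\tau_0$, the points $\theta_0\theta(\tau)$ with $\tau\geq\tau_0$ are dense in $\T_f$.
Hence $Y_\theta=0$ for all $\theta$.
If $\kappa=1$, this contradicts $A_*\neq0$.
If $\kappa=0$, the coordinates $\theta_\rho$ are distinct characters of $\T_f$, because the numbers $\im\rho$, $\rho\in\mathcal Z_f$, are distinct.
So $\rho A_\rho=\int\overline{\theta_\rho}\,Y_\theta\diff\theta=0$ for every $\rho\in\mathcal Z_f$, which is again a contradiction.

By the claim and compactness, there are $c_0,r_1>0$ such that, for every $\theta$, one has $|Y_\theta|\geq3c_0$ on some ball of radius $r_1$ in $M$.
The horocycle flow is minimal \cite{He} and $M$ is compact.
Thus there is $Q>0$ such that every horocycle arc of length $Q$ meets every ball of radius $r_1$.

Define $t$ by $e^t=T/(Q+1)$.
Choose $\sigma\in[0,Q]$ with $|Y_{\theta(t)}(xa_tu_\sigma)|\geq3c_0$.
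If $T$ is large, \eqref{Eq_Y} gives
\[
\bigl|S_{Df}(x,(\sigma+1)e^t)-S_{Df}(x,\sigma e^t)\bigr|=|I_t(Df)(xa_tu_\sigma)|\geq2c_0N(t).
\]
One of the two integrals on the left has absolute value at least $c_0N(t)\gg N(\log T)$.
\end{proof}

A small move along the geodesic flow changes a weighted integral mainly by lengthening the arc at one end.

\begin{lem}\label{Lem_geodesic}
Let $j\in\{0,1\}$ and let $\varphi$ be a polynomial.
For $y\in M$, $t\geq1$ and $0\leq r\leq1$,
\[
I_t(D^jf,\varphi)(ya_r)-I_t(D^jf,\varphi)(y)=\varphi(1)\,S_{D^jf}\bigl(yu_1a_{-t},(e^r-1)e^t\bigr)+O_\varphi\bigl(rN(t)\bigr).
\]
\end{lem}

\begin{proof}
Write $g=D^jf$ and $x=ya_{-t}$.
By \eqref{Eq_weighted}, $\partial_tI_t(g,\varphi)=I_t(Dg,\varphi)\ll_\varphi N(t)$.
At the cost of an error $O_\varphi(rN(t))$, we may therefore replace $I_t(g,\varphi)(ya_r)$ by
\[
I_{t+r}(g,\varphi)(ya_r)=\int_0^{e^{t+r}}\varphi(e^{-t-r}s)\,g(xu_s)\diff s .
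\]
The range $0\leq s\leq e^t$ contributes $I_t(g,\varphi(e^{-r}\cdot))(y)$.
By \eqref{Eq_weighted}, this equals $I_t(g,\varphi)(y)+O_\varphi(rN(t))$.
On the remaining range, the function $\varphi(e^{-t-r}s)-\varphi(1)$ has supremum and total variation $O_\varphi(r)$.
An integration by parts and \eqref{Eq_upper} show that this range contributes
\[
\varphi(1)\,S_g\bigl(xu_{e^t},(e^r-1)e^t\bigr)+O_\varphi(rN(t)).
\]
Finally, $xu_{e^t}=yu_1a_{-t}$.
\end{proof}

\begin{lem}\label{Lem_Holder}
There are $C_1,c_1>0$ and $r_0\in(0,1]$ such that, for all $\theta\in\T_f$ and $y\in M$,
\begin{align}
|B^jZ_\theta(ya_r)-B^jZ_\theta(y)|&\leq C_1r^H&&(0\leq r\leq1,\ j=0,1),\label{Eq_Holder}\\
\max_{0\leq r'\leq r}|BZ_\theta(ya_{r'})-BZ_\theta(y)|&\geq c_1r^H&&(0<r\leq r_0).\label{Eq_reverse}
\end{align}
\end{lem}

\begin{proof}
Apply Lemma~\ref{Lem_geodesic} with $\varphi=(2s-1)^j$, so that $\varphi(1)=1$.
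Divide by $N(t)$, and let $t$ tend to infinity along a sequence as in \eqref{Eq_limits}.
The bound \eqref{Eq_Holder} then follows from \eqref{Eq_upper}.

For fixed $r>0$, Lemma~\ref{Lem_lower} with $T=(e^r-1)e^t$ gives
\[
\max_{0\leq r'\leq r}\bigl|S_{Df}\bigl(yu_1a_{-t},(e^{r'}-1)e^t\bigr)\bigr|\geq(c+o(1))\,r^HN(t)\qquad(t\to\infty).
\]
So the left side of \eqref{Eq_reverse} is at least $cr^H-O(r)$, uniformly in $y$ and $\theta$.
Since $H<1$, this is at least $\frac c2r^H$ for small $r$.
\end{proof}

\subsection{Small values of the derivative}\label{sub_sublevel}

A function that satisfies a H\"older bound and the reverse bound with the same exponent has porous level sets.
This is a familiar argument for Weierstrass-type functions; compare \cite{PU}.

\begin{proof}[Proof of Proposition~\ref{Prop_key}(\ref{It_sublevel})]
Fix $y$ and $\theta$, and put $w(r)=BZ_\theta(ya_r)$.
Choose an integer $m\geq2$ with $C_1m^{-H}\leq c_1/4$.
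Let $J$ be a closed interval of length $|J|\leq r_0$.
By \eqref{Eq_reverse}, it contains a point where $|w|\geq\frac12c_1|J|^H$.
Divide $J$ into $m$ equal closed subintervals.
By \eqref{Eq_Holder}, we have $|w|\geq\frac14c_1|J|^H$ throughout one of them, and we discard that one.

Start from $[0,r_0]$ and repeat this operation $n$ times.
The set of $r\in[0,r_0]$ with
\[
|w(r)|<\tfrac14c_1(r_0m^{-n})^H
\]
is then covered by $(m-1)^n$ intervals of length $r_0m^{-n}$.
Hence $\{r\in[0,r_0]:|w(r)|\leq\epsilon\}$ has measure $\ll\epsilon^\alpha$, where
\[
\alpha=\min\Bigl(1,\ \frac{-\log(1-1/m)}{H\log m}\Bigr).
\]
The bound is uniform in $y$ and $\theta$.
Integrating over $y$, and using the invariance of $\vol$ under the geodesic flow, we obtain the result.
\end{proof}

\subsection{Existence of the density and convergence}\label{sub_end}

We now integrate by parts along the flow $b_\tau$.
This way of passing from a non-degenerate directional derivative to estimates in total variation is standard in probability; see \cite{DLS,BKZ}.
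We write $\mathcal L(F)$ for the law of a function $F$ on $(M,\vol)$.

\begin{lem}\label{Lem_IBP}
Let $F$ be $L'$-regular.
For all $h\in\R$ and $\epsilon>0$,
\[
\|\mathcal L(F+h)-\mathcal L(F)\|_{\TV}\ll L'|h|\epsilon^{-2}+\vol\{|BF|\leq\epsilon\},
\]
with an absolute implied constant.
\end{lem}

\begin{proof}
Let $\phi$ be continuous with $\|\phi\|_\infty\leq1$, and put $\psi(z)=\int_z^{z+h}\phi$.
Then $|\psi|\leq|h|$ and $\psi'(z)=\phi(z+h)-\phi(z)$, so we must bound $\int\psi'(F)\diff\!\vol$.

Fix a smooth function $\chi:\R\to[0,1]$ that vanishes on $[-\frac12,\frac12]$ and equals $1$ outside $[-1,1]$.
Put $k(w)=\chi(w/\epsilon)/w$, so that $k'\ll\epsilon^{-2}$.
Since $b_\tau$ preserves volume,
\begin{multline*}
\int_M\bigl(\psi(F(yb_\tau))-\psi(F(y))\bigr)\,k(BF(y))\diff\!\vol(y)\\
=\int_M\psi(F(y))\,\bigl(k(BF(yb_{-\tau}))-k(BF(y))\bigr)\diff\!\vol(y)\ll|h|\epsilon^{-2}L'|\tau| .
\end{multline*}
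Dividing by $\tau$ and letting $\tau\to0$ gives
\[
\int_M\psi'(F)\,\chi(BF/\epsilon)\diff\!\vol\ll L'|h|\epsilon^{-2}.
\]
The integral of $\psi'(F)(1-\chi(BF/\epsilon))$ has absolute value at most $2\vol\{|BF|\leq\epsilon\}$.
\end{proof}

For $h>0$ let $\omega_h=h^{-1}\mathbf 1_{[0,h]}$.
Averaging Lemma~\ref{Lem_IBP} over shifts in $[0,h]$, we find that the same bound holds for $\|\mathcal L(F)*\omega_h-\mathcal L(F)\|_{\TV}$.

\begin{lem}\label{Lem_compare}
Let $L$ and $\alpha$ be as in Proposition~\ref{Prop_key}.
Suppose that $F$ is $2L$-regular and that $\|F-Z_\theta\|_\infty\leq\eta$ for some $\theta\in\T_f$ and $\eta>0$.
Then
\[
\|\mathcal L(F)-\mu_\theta\|_{\TV}\ll\eta^{\alpha/6},
\]
uniformly in $F$ and $\theta$.
\end{lem}

\begin{proof}
We may assume that $\eta\leq1$.
Take $h=\eta^{1/2}$ and $\epsilon=\eta^{1/6}$.
By \eqref{Eq_Landau}, $\|BF-BZ_\theta\|_\infty\ll\eta^{1/2}\leq\epsilon$.
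Proposition~\ref{Prop_key}(\ref{It_sublevel}) therefore gives $\vol\{|BF|\leq\epsilon\}\ll\epsilon^\alpha$.
By Lemma~\ref{Lem_IBP}, convolution with $\omega_h$ changes each of $\mathcal L(F)$ and $\mu_\theta$ by $O(\eta^{1/6}+\eta^{\alpha/6})$ in total variation.
For the convolved measures we have
\[
\|\mathcal L(F)*\omega_h-\mu_\theta*\omega_h\|_{\TV}
\leq\int_M\bigl\|\omega_h(\cdot-F(y))-\omega_h(\cdot-Z_\theta(y))\bigr\|_{L^1(\R)}\diff\!\vol(y)\leq\frac{2\eta}h=2\eta^{1/2}.
\]
Adding the three bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th_main}]
Apply Lemma~\ref{Lem_IBP} to $Z_\theta$ with $\epsilon=|h|^{1/(2+\alpha)}$.
By Proposition~\ref{Prop_key},
\begin{equation}\label{Eq_modulus}
\|\mathcal L(Z_\theta+h)-\mu_\theta\|_{\TV}\ll|h|^{\gamma_0},\qquad\gamma_0=\frac\alpha{2+\alpha}.
\end{equation}
Thus the absolutely continuous measures $\mu_\theta*\omega_h$ converge to $\mu_\theta$ in total variation as $h\to0$.
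So $\mu_\theta$ has a density $p_\theta$, and \eqref{Eq_modulus} is the stated bound for its translates.

Put $d_n=p_\theta*\omega_{2^{-n-1}}-p_\theta*\omega_{2^{-n}}$.
Then $\|d_n\|_1\ll2^{-n\gamma_0}$ and $\|d_n\|_\infty\ll2^n$, whence
\[
\|d_n\|_q\ll2^{n(q-1-\gamma_0)/q}.
\]
For $1\leq q<1+\gamma_0$, the series $p_\theta=p_\theta*\omega_1+\sum_{n\geq0}d_n$ therefore converges in $L^q$, with a bound independent of $\theta$.
The continuity of $\theta\mapsto p_\theta$ in $L^1$ follows from Lemma~\ref{Lem_compare} with $F=Z_{\theta'}$.
This proves (\ref{It_ac}) for every $\gamma\in(0,\gamma_0]$.

Finally, $\nu_T=\mathcal L(F_{\log T})$.
Lemma~\ref{Lem_compare} and \eqref{Eq_approx} give (\ref{It_TV}) with $\gamma=\frac\alpha6\min(1,\delta_0)$, and this number is at most $\gamma_0$.
\end{proof}

\section{Shape of the limiting distributions}\label{Sec_shape}

Both parts of Theorem~\ref{Th_shape} come from upper bounds on the speed at which $Z_\theta$ varies.

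\subsection{Positivity inside the support}

\begin{proof}[Proof of Theorem~\ref{Th_shape}(\ref{It_pos})]
Let $m_\theta^-<z_1<z_2<m_\theta^+$.
The sets $\{Z_\theta<z_1\}$ and $\{Z_\theta>z_2\}$ are open and non-empty.
Since the flow $b_\tau$ is mixing, there is $\tau_1>0$ such that
\[
\Omega=\{y:Z_\theta(y)<z_1,\ Z_\theta(yb_{\tau_1})>z_2\}
\]
has positive volume.
Let $J\subset[z_1,z_2]$ be an interval.
For $y\in\Omega$, the function $\tau\mapsto Z_\theta(yb_\tau)$ crosses $J$ during $[0,\tau_1]$.
It therefore spends a time at least $|J|/\|BZ_\theta\|_\infty$ in $J$.
By invariance of the volume,
\[
\mu_\theta(J)=\frac1{\tau_1}\int_M\int_0^{\tau_1}\mathbf 1_J\bigl(Z_\theta(yb_\tau)\bigr)\diff\tau\diff\!\vol(y)
\geq\frac{\vol(\Omega)}{\tau_1\|BZ_\theta\|_\infty}\,|J| .
\]
The Lebesgue differentiation theorem gives the lower bound for $p_\theta$ on $[z_1,z_2]$.
\end{proof}

\subsection{Behaviour at the ends of the support}

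\begin{proof}[Proof of Theorem~\ref{Th_shape}(\ref{It_edge})]
For $0\leq\sigma\leq1$ we have
\[
I_t(f)(yu_\sigma)-I_t(f)(y)=S_f(yu_1a_{-t},\sigma e^t)-S_f(ya_{-t},\sigma e^t).
\]
By \eqref{Eq_upper} and \eqref{Eq_limits}, it follows that $Z_\theta(yu_\sigma)-Z_\theta(y)\ll\sigma^H$.

Let $y_0$ be a point where $Z_\theta$ attains its maximum, so that $BZ_\theta(y_0)=0$.
The $L$-regularity of $Z_\theta$, the bound \eqref{Eq_Holder} and the last estimate give
\[
Z_\theta(y_0b_\tau a_ru_\sigma)\geq m_\theta^+-C\bigl(\tau^2+r^H+\sigma^H\bigr)\qquad(0\leq\tau,r,\sigma\leq1).
\]
The matrices $B$, $X$, $U$ form a basis of the Lie algebra of $G$.
Thus $(\tau,r,\sigma)$ are local coordinates near $y_0$, in which $\vol$ has a smooth positive density.
The set $\{Z_\theta\geq m_\theta^+-\epsilon\}$ contains a coordinate box with sides $\gg\epsilon^{1/2}$, $\epsilon^{1/H}$ and $\epsilon^{1/H}$.
This gives the lower bound at $m_\theta^+$, and replacing $f$ by $-f$ gives it at $m_\theta^-$.

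Suppose now that $p_\theta$ agrees almost everywhere with a function in $C^k(\R)$.
This function vanishes to the right of $m_\theta^+$, so Taylor's formula gives
\[
\mu_\theta\bigl([m_\theta^+-\epsilon,m_\theta^+]\bigr)=o(\epsilon^{k+1})\qquad(\epsilon\to0).
\]
Comparing with the lower bound, we get $k<\frac2H-\frac12$.
\end{proof}

\begin{thebibliography}{BKZ18}

\bibitem[BKZ18]{BKZ}
V.~I. Bogachev, E.~D. Kosov and G.~I. Zelenov, \emph{Fractional smoothness of distributions of polynomials and a fractional analog of the Hardy--Landau--Littlewood inequality}, Trans. Amer. Math. Soc. \textbf{370} (2018), 4401--4432.

\bibitem[BF14]{BF}
A.~Bufetov and G.~Forni, \emph{Limit theorems for horocycle flows}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{47} (2014), 851--903; arXiv:1104.4502.

\bibitem[Bur90]{Bu}
M.~Burger, \emph{Horocycle flow on geometrically finite surfaces}, Duke Math. J. \textbf{61} (1990), 779--803.

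\bibitem[DLS98]{DLS}
Yu.~A. Davydov, M.~A. Lifshits and N.~V. Smorodina, \emph{Local properties of distributions of stochastic functionals}, Transl. Math. Monogr. \textbf{173}, Amer. Math. Soc., 1998.

\bibitem[Dev20]{De}
L.~Devin, \emph{Chebyshev's bias for analytic $L$-functions}, Math. Proc. Cambridge Philos. Soc. \textbf{169} (2020), 103--140; arXiv:1706.06394.

\bibitem[FF03]{FF}
L.~Flaminio and G.~Forni, \emph{Invariant distributions and time averages for horocycle flows}, Duke Math. J. \textbf{119} (2003), 465--526.

\bibitem[FK20]{FK}
G.~Forni and A.~Kanigowski, \emph{Time-changes of Heisenberg nilflows}, Ast\'erisque \textbf{416} (2020), 253--299; arXiv:1711.05543.

\bibitem[Fur73]{Fu}
H.~Furstenberg, \emph{The unique ergodicity of the horocycle flow}, Recent advances in topological dynamics, Lecture Notes in Math. \textbf{318}, Springer, 1973, 95--115.

\bibitem[Hed36]{He}
G.~A. Hedlund, \emph{Fuchsian groups and transitive horocycles}, Duke Math. J. \textbf{2} (1936), 530--542.

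\bibitem[PU89]{PU}
F.~Przytycki and M.~Urba\'nski, \emph{On the Hausdorff dimension of some fractal sets}, Studia Math. \textbf{93} (1989), 155--186.

\bibitem[Rat87]{Rat}
M.~Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems \textbf{7} (1987), 267--288.

\bibitem[Rav23]{Rav}
D.~Ravotti, \emph{Asymptotics and limit theorems for horocycle ergodic integrals \`a la Ratner}, with an appendix by E.~Corso, J. \'Ec. polytech. Math. \textbf{10} (2023), 305--334; arXiv:2107.02090.

\bibitem[RS94]{RS}
M.~Rubinstein and P.~Sarnak, \emph{Chebyshev's bias}, Experiment. Math. \textbf{3} (1994), 173--197.

\end{thebibliography}

\end{document}
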